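\documentclass[a4paper, 11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\inter}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Spinc}{Spin^c}

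\title[A converse to the correction term inequality]{A converse to the correction term inequality for definite 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smooth 4-manifolds; intersection forms; correction terms; integral lattices; Brieskorn spheres}

\begin{document}

\begin{abstract}
We prove a converse to the inequality of Fr\o yshov and Ozsv\'ath--Szab\'o. Given a linking form, a list of correction terms, and finitely many definite lattices which present the form and satisfy the inequality, there is one rational homology 3-sphere with these invariants which bounds all of the lattices, up to stabilization. The correction terms may be any numbers with the standard symmetry and congruence properties. In particular, some integral homology sphere with $d=2$ bounds exactly the fifteen stable classes in Elkies's list. We also show that every nonempty set of definite lattices in one genus is, after rescaling, exactly the set of definite forms bounded by some rational homology sphere. Finally, every nonzero negative definite unimodular lattice without vectors of square $-1$ is the intersection form of the minimal resolution of a Brieskorn singularity.
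\end{abstract}
\maketitle

\section{Introduction}
Manifolds in this paper are smooth, compact, connected and oriented, and Floer homology has coefficients in $\F=\Z/2$. A \emph{filling} of a rational homology 3-sphere $Y$ is a 4-manifold with boundary $Y$. Two negative definite lattices are \emph{stably equivalent} if they become isomorphic after copies of $\langle-1\rangle$ are added to each. Following Choe and Park \cite{CP}, we write $\inter(Y)$ for the set of stable classes of intersection forms of negative definite fillings of $Y$. Donaldson's theorem \cite{Don} says that $\inter(S^3)$ has one element.

For general $Y$, the basic restrictions come from the linking form and the correction terms. We say that a lattice $\Lambda$ \emph{presents} $Y$ if it is equipped with an isometry between $\Lambda^*/\Lambda$ and the linking form of $Y$. Each characteristic covector $\xi$ of $\Lambda$ then determines a spin$^c$ structure $[\xi]$ on $Y$. For negative definite $\Lambda$, put
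\[
d_\Lambda(\ft)=\max_{[\xi]=\ft}\frac{\xi\cdot\xi+\rk\Lambda}{4}.
\]
If $\Lambda$ is unimodular, this is a single number, denoted $\delta(\Lambda)$. The form $\Lambda$ of a negative definite filling $X$ presents $Y$ whenever $H_1(X)=0$ or $|H_1(Y)|$ is square-free. In that case
\begin{equation}\label{eq:os}
d_\Lambda(\ft)\leq d(Y,\ft)\qquad\text{for all }\ft\in\Spinc(Y),
\end{equation}
by a theorem of Ozsv\'ath and Szab\'o \cite{OSabs} which parallels an earlier one of Fr\o yshov \cite{Fro}.

Choe and Park used correction terms together with Donaldson's theorem to prove that $\inter(Y)$ is finite if $Y$ has a positive definite filling, and they raised the problem of finding its order. Their example was the Poincar\'e sphere $\Sigma$. It has $d=2$, and Elkies \cite{Elk2} showed that exactly $15$ stable classes of unimodular lattices have $\delta\leq2$. Scaduto \cite{Sca}, extending Fr\o yshov's thesis, proved with instantons that only two of them come from fillings of $\Sigma$ without 2-torsion in their homology. There are classifications of the same kind for surgeries on knots of slice genus at most two \cite{Sca, GS}, and five of the fifteen classes are known to be bounded by $\Sigma(3,4,11)$ \cite{GS}. For lens spaces, see \cite{AMP}. These results concern particular families of 3-manifolds. Here we consider the general realization problem.

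\begin{question}
Which sets of lattices occur as $\inter(Y)$? Do the linking form and the correction terms of $Y$ impose any restriction other than \eqref{eq:os}?
\end{question}

Our main theorem answers the second question for lattices presenting $Y$. It also determines which functions occur as correction terms.

\begin{theorem}\label{thm:main}
Let $Y$ be a rational homology 3-sphere, and let $f\colon\Spinc(Y)\to\Q$ be a conjugation-invariant function with $f\equiv d(Y,\cdot)\pmod{2\Z}$. Let $\Lambda_1,\dots,\Lambda_r$ be negative definite lattices presenting $Y$, with $r\geq 0$ and $d_{\Lambda_i}\leq f$ for all $i$. Then there is a rational homology 3-sphere $Y'$ with the same linking form as $Y$ such that
\begin{itemize}
\item $d(Y',\ft)=f(\ft)$ for all $\ft$, and
\item for each $i$, $Y'$ has a simply connected filling with intersection form $\Lambda_i\oplus\langle-1\rangle^{n_i}$ for some $n_i\geq0$.
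\end{itemize}
\end{theorem}

The set $\Spinc(Y)$ and the correction terms modulo $2$ are determined by the linking form. So the hypotheses are algebraic, and all of them are necessary.

\begin{corollary}\label{cor:15}
Let $k\geq0$. Every finite set of stable classes of unimodular lattices with $\delta\leq2k$ is contained in $\inter(Y)$ for some integral homology sphere $Y$ with $d(Y)=2k$. For $k\leq3$ one can choose $Y$ so that
\[
\inter(Y)=\{[\Lambda]\mid\Lambda\text{ is unimodular and }\delta(\Lambda)\leq2k\}.
\]
In particular, there is an integral homology sphere with $d(Y)=2$ and $|\inter(Y)|=15$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} to $S^3$ and $f=2k$. The displayed set contains $\inter(Y)$ by \eqref{eq:os}, and it is finite for $k\leq3$ by \cite{Elk1, Elk2, Gau}.
\end{proof}

Thus, for every $k$, the number of stable classes with $\delta\leq2k$ is the best possible bound for $|\inter(Y)|$ among integral homology spheres with $d=2k$.

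Our second theorem concerns the first question. It shows that, apart from a scaling factor, an arbitrary subset of a genus can be realized exactly. Write $\Lambda(m)$ for $\Lambda$ with its form multiplied by $m$.

\begin{theorem}\label{thm:exact}
Let $\Lambda_1,\dots,\Lambda_r$, $r\geq1$, be nonzero negative definite lattices in the same genus. For infinitely many $m$ there is a rational homology 3-sphere $Y$ with
\[
\inter(Y)=\{[\Lambda_1(m)],\dots,[\Lambda_r(m)]\}.
\]
\end{theorem}

No assumption is made here on the homology of the fillings. Since there are genera with arbitrarily many classes, every positive integer is the order of some $\inter(Y)$.

Both theorems rest on a construction which realizes the maximum of correction terms. A framed link in $Y$ is \emph{admissible} if its components are null-homologous, its linking numbers vanish, and its framings are $\pm1$. Write $Y\sim Y'$ if $Y'$ is obtained from $Y$ by surgery on an admissible link. This is the surgery equivalence studied by Cochran, Gerges and Orr \cite{CGO}. Write $Y\preceq Y'$ if all the framings are $-1$. In that case $\inter(Y)\subset\inter(Y')$ and $d(Y,\cdot)\leq d(Y',\cdot)$.

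\begin{theorem}\label{thm:max}
Let $Y$ be a rational homology 3-sphere and let $Y_1,\dots,Y_r\sim Y$, with $r\geq1$. There is $Y^+\sim Y$ such that $Y_i\preceq Y^+$ for all $i$, and
\[
d(Y^+,\ft)=\max_i d(Y_i,\ft)\qquad\text{for all }\ft\in\Spinc(Y).
\]
\end{theorem}

To prove it, we obtain each $Y_i$ by $(-1)$-surgery on a link $L_i$ in a common 3-manifold, and we do all the surgeries at once. Before doing so we twist the different $L_i$ around one another, without changing any $L_i$ or any linking number. The twisting pushes every term of the link surgery formula that involves two of the $L_i$ into very negative degrees. What remains in high degrees comes from the individual $Y_i$.

\begin{remark}
Theorem \ref{thm:main} constructs a new 3-manifold, and it does not compute $\inter(Y)$ for a given $Y$. Scaduto's theorem shows that one cannot always take $Y'=Y$ when $f=d(Y,\cdot)$. Stabilization is also needed: by Rokhlin's theorem, no homology sphere has simply connected fillings with forms $0$ and $-E_8$.
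\end{remark}

\subsection*{Brieskorn spheres}
For a single unimodular lattice there is a classical choice of 3-manifold. The following extends the relation between $E_8$ and $x^2+y^3+z^5=0$ to all such lattices, including for instance the Leech lattice. Other Brieskorn spheres bounding $-E_8$ were found by Tange \cite{Tan}.

\begin{theorem}\label{thm:brieskorn}
Let $\Lambda\neq0$ be a negative definite unimodular lattice with no vector of square $-1$. There are pairwise coprime $p,q,r\geq2$ such that $\Lambda$ is the intersection form of the minimal resolution of $x^p+y^q+z^r=0$. Moreover, $d(\Sigma(p,q,r))=\delta(\Lambda)$.
\end{theorem}

\subsection*{Further questions}
We do not know which sets of unimodular lattices occur as $\inter(Y)$ without rescaling. In particular, can an integral homology sphere have a negative definite filling but no diagonal one? It would also be interesting to extend Theorem \ref{thm:main} to lattices whose determinant is a proper divisor of $|H_1(Y)|$.

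\section{Preliminary}\label{sec:prelim}
We fix notation and state the results that we quote.

\subsection{Lattices and linking forms}
Lattices are integral and nondegenerate. The group $G_\Lambda=\Lambda^*/\Lambda$ carries the form $b(x,y)=x\cdot y\in\Q/\Z$. A \emph{refinement} of $b$ is a function $q\colon G_\Lambda\to\Q/\Z$ with $q(x+y)-q(x)-q(y)=b(x,y)$. Its conjugate is $\bar q(x)=q(-x)$. Let $\Char(\Lambda)$ be the set of $\xi\in\Lambda^*$ with $\xi\cdot v\equiv v\cdot v\pmod 2$ for all $v\in\Lambda$. The formula
\[
q_\xi(x)=\tfrac12(x\cdot x-\xi\cdot x)
\]
gives a bijection from $\Char(\Lambda)/2\Lambda$ to the set of refinements.

Suppose that an isomorphism $G_\Lambda\to G_\Gamma$ reverses the sign of the forms. The preimage of its graph in $\Lambda^*\oplus\Gamma^*$ is a unimodular lattice, the \emph{gluing} $\Lambda\cup\Gamma$. A vector $(\xi,\eta)$ is characteristic for $\Lambda\cup\Gamma$ if and only if $\xi$ and $\eta$ are characteristic and $q_\xi+q_\eta$ vanishes on the graph.

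\begin{theorem}[\cite{Elk1, OwS}]\label{thm:elkies}
A positive definite lattice of rank $n$ has a characteristic covector with $|\xi|^2\leq n$. If it is unimodular and has none with $|\xi|^2<n$, then it is isomorphic to $\Z^n$.
\end{theorem}

For a rational homology sphere $Y$ we regard the linking form as a form on $H^2(Y)\cong H_1(Y)$. Its refinements correspond bijectively to spin$^c$ structures \cite{DM}. We choose signs so that, for every filling $X$, every $\fs\in\Spinc(X)$ and every $x\in H^2(X)$,
\[
q_{\fs|_Y}(x|_Y)\equiv\tfrac12\big(x\cdot x-c_1(\fs)\cdot x\big)\pmod\Z.
\]
If $\Lambda$ presents $Y$, then $[\xi]$ is the spin$^c$ structure with refinement $q_\xi$. Every $Y$ is presented by some negative definite lattice \cite[Section 6]{Edm}.

\subsection{Correction terms and surgery equivalence}
We grade $HF^-$ so that the generator of $HF^-(S^3)=\F[U]$ has degree $0$. Then $d(Y,\ft)$ is the largest degree of an element of $HF^-(Y,\ft)$ which is not $U$-torsion. By \cite{OSabs}, it is invariant under conjugation and additive under connected sum, and it is congruent modulo $2$ to $(c_1(\fs)^2-\sigma(X))/4$ for any spin$^c$ filling $(X,\fs)$. If $X$ is negative definite, then \cite[Theorem 9.6]{OSabs} gives
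\begin{equation}\label{eq:osgeneral}
c_1(\fs)^2+b_2(X)\leq4d(Y,\fs|_Y).
\end{equation}
A negative definite 2-handle cobordism $(W,\fs)$ between rational homology spheres induces a map of degree $(c_1(\fs)^2+b_2(W))/4$, which becomes an isomorphism when $U$ is inverted.

Write $Y(L)$ for surgery on a framed link $L\subset Y$. If $L$ is admissible, the trace of the surgery identifies the first homology groups, the linking forms and the spin$^c$ structures of $Y$ and $Y(L)$. Every spin$^c$ structure on the trace restricts to corresponding structures on the two ends, and the correction terms agree modulo $2$. The dual link in $Y(L)$ is admissible, with the opposite framings. An admissible link in $Y(L)$ can be slid over $L$ until its linking numbers with $L$ vanish. Hence $\sim$ is an equivalence relation and $\preceq$ is transitive. A manifold equivalent to $Y$ always comes with the resulting identifications, and the relations we write respect them.

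If $Y\preceq Y'$, attaching the trace to a filling of $Y$ adds copies of $\langle-1\rangle$ to its form and preserves simple connectivity. Since $-\Sigma$ is $(+1)$-surgery on the right-handed trefoil, we have $Y\#(-\Sigma)\preceq Y\preceq Y\#\Sigma$. Connected sum with $\pm\Sigma$ shifts all of $HF^-$ by $\pm2$.

\begin{lemma}\label{lem:link}
If $\Lambda$ presents $Y$, then $Y=S^3(L\cup E)$ for a link with linking matrix $\Lambda\oplus\operatorname{diag}(\pm1)$, in such a way that the given isometry of linking forms is induced. In particular $S^3(L)\sim Y$, and $Y$ is surgery on a link with linking matrix $\Lambda$ in the integral homology sphere $S^3(E)$.
\end{lemma}
\begin{proof}
This is the classical stable classification of presentations; see \cite{Dur}. Let $\Lambda'$ be the linking lattice of any surgery description of $Y$. Lift the isometry $G_{\Lambda'}\to G_\Lambda$ to a homomorphism $\phi\colon\Lambda'^*\to\Lambda^*$, and let $M=(-\Lambda)\cup\Lambda'$. The map $y\mapsto(\phi y,\phi y,y)$ embeds $\Lambda'^*$ isometrically in $(\Lambda\oplus M)^*$ and carries $\Lambda'$ into $\Lambda\oplus M$. So $\Lambda'$ is an orthogonal summand, and we get an isometry $\Lambda'\oplus M'\cong\Lambda\oplus M$ inducing the given one, with $M'$ unimodular. After adding $\langle1\rangle\oplus\langle-1\rangle$, both $M$ and $M'$ are diagonal. Blow-ups and handle slides realize this isometry.
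\end{proof}

\subsection{The link surgery formula}
Let $L$ be an oriented framed link in an integral homology sphere $B$, with negative definite linking matrix $\Lambda$. For a sublink $S$, let $|S|$ be its number of components, and let $W_S$ be the 2-handle cobordism from $B(S)$ to $B(L)$. Manolescu and Ozsv\'ath \cite[Theorem 1.1]{MO} construct a complex $\cC$ of $\F[U]$-modules, split over $\Spinc(B(L))$, whose homology is $HF^-(B(L))$. It has the following properties.

\begin{enumerate}
\item[(S1)] As a module, $\cC$ is a sum of complexes $\mathfrak A(S,s)$, where $S\subset L$ and $s$ runs over a coset of $\Z^{|L|}$. The differential consists of the internal differentials and of maps which make $S$ smaller. For $S\neq\emptyset$, the homology of $\mathfrak A(S,s)$ is that of the link Floer complex of $S$ over $\F[\mathcal U_i,\mathcal V_i]_{i\in S}$ in the Alexander multigrading $s^S$, where $s_i^S=s_i-\frac12\lk(K_i,L\setminus S)$ and $K_i$ is the $i$th component of $L$.
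\item[(S2)] The degree on $\mathfrak A(S,s)$ is $M+|S|+g(s)$. Here $M$ is the Maslov grading, $g(s)=\frac14(c_s^T\Lambda^{-1}c_s+|L|)$, and $c_s=2s-\Lambda(1,\dots,1)^T$.
\item[(S3)] The terms indexed by sublinks of $S$ form a subcomplex $\cC_S$. Its homology is the sum, over $\fs\in\Spinc(W_S)$, of the modules $HF^-(B(S),\fs|_{B(S)})$ with degrees raised by $(c_1(\fs)^2+b_2(W_S))/4$. The summand for $\fs$ lies over $\fs|_{B(L)}$.
\end{enumerate}

For (S2), see \cite[Section 9.3]{MO} and \cite[Section 10]{Zem23}. Property (S3) follows from \cite[Theorem 14.3]{MO}, which identifies the inclusion of each summand with the nonzero cobordism map. By (S2), $\cC$ is finite-dimensional in each degree. We work one degree at a time, so the completions in \cite{MO} play no role.

For a nonempty oriented link $S\subset B$, let $\omega(S)$ be the largest value of $M-\sum_iA_i$ on the support of $\widehat{HFL}(B,S)$, where the $A_i$ are the Alexander gradings \cite{OSlink}.

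\begin{lemma}\label{lem:degree}
There is a constant $c(\Lambda)$, depending only on the matrix $\Lambda$, with the following property. Let $\cF$ be a nonempty family of sublinks of $L$ which is closed under passing to sublinks, and let $\cC_\cF=\sum_{S\in\cF}\cC_S$. If $\omega(S)+c(\Lambda)\leq D$ for all $S\notin\cF$, then $H_k(\cC_\cF)\to H_k(\cC)$ is surjective for all $k>D$.
\end{lemma}
\begin{proof}
Filter the link Floer complex of $S$ by the total exponent of the variables. The homology of the associated graded complex is $\widehat{HFL}(B,S)\otimes\F[\mathcal U_i,\mathcal V_i]$. The variable $\mathcal U_i$ lowers $(M,A_i)$ by $(2,1)$, and $\mathcal V_i$ raises $A_i$ by $1$ and preserves $M$. So both lower $M-\sum A_i$. Hence the homology of $\mathfrak A(S,s)$ lies in degrees at most
\[
\omega(S)+\sum_{i\in S}s^S_i+|S|+g(s).
\]
Since $\Lambda$ is negative definite, the sum of the last three terms has an upper bound $c(\Lambda)$. Filtering $\cC/\cC_\cF$ by $|S|$, we see that its homology vanishes in degrees above $D$.
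\end{proof}

\section{Realizing the maximum of correction terms}\label{sec:max}
In this section we prove Theorem \ref{thm:max}. We begin with a simpler use of Lemma \ref{lem:degree}, which shows that every lattice attains equality in \eqref{eq:os} for some 3-manifold.

\begin{proposition}\label{prop:sharp}
Let $\Lambda$ be a negative definite lattice presenting $Y$. There is $Y_\Lambda\sim Y$ which has a simply connected filling with form $\Lambda$ and satisfies $d(Y_\Lambda,\cdot)=d_\Lambda$.
\end{proposition}
\begin{proof}
Take $L\subset S^3$ from Lemma \ref{lem:link}, and tie $m$ right-handed trefoils into each component, keeping the framings. Let $Y_\Lambda$ be the resulting surgery. The trace of the link is the required filling. Crossing changes within a component are effected by $(\pm1)$-surgeries on small unknots having linking number zero with every component, so $Y_\Lambda\sim Y$.

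The knot Floer homology of the right-handed trefoil has $M-A=-1$. By the K\"unneth formula \cite{OSlink}, $\omega(S)$ therefore drops by $m|S|$. For large $m$, Lemma \ref{lem:degree} applies with $\cF=\{\emptyset\}$ and $D=\min d_\Lambda$. By (S3), the part of $H_*(\cC_\emptyset)$ over $\ft$ vanishes above degree $d_\Lambda(\ft)$. Hence so does $HF^-(Y_\Lambda,\ft)$, and $d(Y_\Lambda,\ft)\leq d_\Lambda(\ft)$. The opposite inequality is \eqref{eq:os}.
\end{proof}

The next lemma replaces the trefoils by a modification that is visible only when two given components are both present. Its proof is modelled on the behavior of Kauffman states in a twist region \cite{OSalt}.

\begin{lemma}\label{lem:twist}
Let $K$ and $K'$ be distinct components of an oriented link $L$ in an integral homology sphere $B$, and let $N\in\R$. One can modify $L$ so that
\begin{itemize}
\item the linking numbers are unchanged,
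\item every sublink not containing both $K$ and $K'$ is unchanged up to isotopy, and
\item every sublink $S$ containing both has $\omega(S)\leq N$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose two disjoint balls, each meeting $L$ in a trivial 2-strand braid with one strand in $K$ and one in $K'$. Arrange that the strands are coherently oriented in the first ball and oppositely oriented in the second. Insert $a$ right-handed full twists in the first ball and $b$ in the second. This changes $\lk(K,K')$ by $a-b$, and the second condition holds for all $a$ and $b$. Fix a sublink $S\supset K\cup K'$ and denote the modified sublink by $S(a,b)$. We shall prove that
\begin{equation}\label{eq:twist}
\omega(S(a,b))\leq C-a
\end{equation}
with $C$ independent of $a,b\geq0$. The lemma follows by taking $a=b$ large.

\emph{Gradings.} Consider a multi-pointed Heegaard diagram of $S$ with basepoints $\bw$ and $\bz$. For a sublink $T$, let $\bw_T$ consist of the $z$-basepoints on $T$ and the $w$-basepoints off $T$. The absolute Maslov gradings defined by $\bw$ and $\bw_T$ satisfy
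\begin{equation}\label{eq:gr}
\gr_\bw-\gr_{\bw_T}=2\sum_{i\in T}A_i-\lk(T,S\setminus T)+e_T,
\end{equation}
where $e_T$ is the number of $w$-basepoints on $T$ minus $|T|$. This is the usual expression for the Alexander grading of $T$ as a difference of Maslov gradings \cite{Zem19}, combined with the shift by half the linking number when the other components are forgotten \cite[Section 3]{MO}.

Put $\gamma=\frac12(\gr_\bw+\gr_\bz)$, and let $\gamma'$ be the same grading after $K'$ is reversed. Applying \eqref{eq:gr} to $T=S$, $K'$ and $S\setminus K'$ gives
\begin{equation}\label{eq:gamma}
\gamma=M-\sum_iA_i-\tfrac12e_S,\qquad\gamma'=\gamma+\lk(K',S\setminus K').
\end{equation}
For a domain $\phi$ from $x$ to $y$ we have $\gamma(x)-\gamma(y)=\mu(\phi)-n_\bw(\phi)-n_\bz(\phi)$. In particular, a bigon containing exactly one basepoint, of either type, preserves $\gamma$.

\emph{The diagrams.} Project $S$ generically to a Heegaard surface $F$ of $B$, so that the braid in the $j$th ball appears as two adjacent parallel strands. Join them by a short arc $c_j$ disjoint from the attaching curves. Divide the projection by basepoints into underpasses and overpasses, where the underpasses are disjoint from each other and from the $\alpha$-curves, and the overpasses are disjoint from each other and from the $\beta$-curves. We may assume that the four endpoints of $c_1$ and $c_2$ are basepoints lying on distinct underpasses and distinct overpasses, and that the two underpasses at $c_j$ leave it on the same side.

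Encircle all underpasses but one by new $\alpha$-curves, and all overpasses but one by new $\beta$-curves, choosing the omitted arcs away from $c_1\cup c_2$. This is a Heegaard diagram of $S$ in which $c_j$ crosses two $\alpha$-curves and two $\beta$-curves. After one handle slide of each kind along $c_j$, it crosses just one of each.

After an isotopy, a neighborhood $D_j$ of $c_j$ is therefore the following model. It is the disk of radius $3$ in $\mathbb C$, with basepoints $\pm i/2$. The $\beta$-curves meet it in the real diameter. The $\alpha$-curves meet it in the arc
\[
\{\pm\rho e^{i\theta(\rho)}\mid0\leq\rho\leq3\},
\]
where $\theta=\pi/4$ on $[0,2]$ and $\theta$ decreases to $-\pi/4$ on $[2,3]$. The two basepoints have the same type in $D_1$ and different types in $D_2$. A diagram $\mathcal H(a,b)$ of $S(a,b)$ is obtained by Dehn twisting the $\alpha$-arcs in the annuli $1\leq\rho\leq2$. This adds to $\theta$ a monotone function, constant outside $[1,2]$, which goes from $0$ to $\pm2\pi a$ in $D_1$ and from $0$ to $\pm2\pi b$ in $D_2$.

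By an isotopy supported away from the disks and the basepoints, arrange that every component $F^\alpha_i$ of $F\setminus\alpha$ meets every component $F^\beta_j$ of $F\setminus\beta$ outside $D_1\cup D_2$. Since $B$ is a homology sphere, every periodic domain has the form $\sum t_i(F^\alpha_i-F^\beta_i)$, where the components are indexed by the basepoints in use. It has multiplicity $t_i-t_j$ on $F^\alpha_i\cap F^\beta_j$. So all the diagrams are admissible, for either orientation of $K'$.

\emph{Outer generators.} Call a generator \emph{outer} if it has no coordinate in the two disks $\rho\leq2$. The set of outer generators does not depend on $(a,b)$. The twisting in $D_2$ can be undone by an isotopy supported in $\rho\leq2$ which avoids $\bw$, and also by one which avoids $\bz$. An isotopy avoiding the basepoints preserves the absolute grading of a generator outside its support, because the constant disk has index zero. So the grading $\gamma_{a,b}(x)$ of an outer generator $x$ in $\mathcal H(a,b)$ is independent of $b$.

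After $K'$ is reversed, the basepoints in $D_1$ have different types. So $\gamma'_{a,b}(x)$ is independent of $a$. By \eqref{eq:gamma},
\[
\gamma_{a,b}(x)=\gamma_{a,0}(x)=\gamma_{0,0}(x)-a.
\]

\emph{The other generators.} A generator has at most one coordinate in $D_j$, since only one $\alpha$-curve meets $D_j$. Two intersection points which are consecutive along the twisted $\alpha$-arc are the corners of an embedded bigon on one side of the real axis. This bigon has index one and contains at most one basepoint. It contains exactly one if both corners lie in $1<\rho<2$, for then $\theta$ changes by $\pm\pi$ between them and the bigon contains half of the unit disk.

We can thus move a coordinate outwards along the $\alpha$-arc to the intersection point with $\rho>2$, and only the first and last steps can change $\gamma$. Hence every generator has $\gamma$-grading within $4$ of that of an outer generator. The group $\widehat{HFL}(B,S(a,b))$ is a graded summand of the homology of a complex spanned by these generators, so \eqref{eq:twist} follows.
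\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $D=\min_{i,\ft}d(Y_i,\ft)$. Write $Y_i=Y(P_i\cup N_i)$, where $P_i\cup N_i$ is admissible, $P_i$ has framings $+1$ and $N_i$ has framings $-1$. Moving these $r$ links separately, and allowing them to cross each other, we can make their union admissible. Then $Z=Y(P_1\cup\dots\cup P_r)$ satisfies $Z\preceq Y(P_i)\preceq Y_i$. After summing $Z$ with copies of $-\Sigma$, we may also assume that
\begin{equation}\label{eq:low}
HF^-_k(Z)=0\qquad\text{for }k>D-1.
\end{equation}

By Lemma \ref{lem:link}, $Z=B(L_0)$ for a link $L_0$ with negative definite linking matrix $\Lambda_0$ in an integral homology sphere $B$. Write $Y_i=Z(L_i)$, where $L_i$ is admissible with framings $-1$. As above, make $L_1\cup\dots\cup L_r$ admissible. Its components are null-homologous in $Z$, so they can be slid over $L_0$ until they have linking number zero with every component of $L_0$. We obtain a link
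\[
L=L_0\cup L_1\cup\dots\cup L_r\subset B
\]
with linking matrix $\Lambda=\Lambda_0\oplus(-I)$ and with $B(L_0\cup L_i)=Y_i$.

Let $\cF$ be the family of sublinks contained in $L_0\cup L_i$ for some $i$. Apply Lemma \ref{lem:twist}, with $N=D-c(\Lambda)$, successively to all pairs $K\subset L_i$, $K'\subset L_j$ with $1\leq i<j$, keeping the framing coefficients. The matrix $\Lambda$ and the sublinks in $\cF$ do not change. Every $S\notin\cF$ contains one of these pairs, and the last step which affects $S$ leaves it with $\omega(S)\leq D-c(\Lambda)$. Let $Y^+$ be surgery on the final link. Then $Y_i\preceq Y^+$, and so $d(Y^+,\ft)\geq\max_id(Y_i,\ft)$.

For the opposite inequality, consider the exact sequence of complexes
\[
0\longrightarrow\cC_{L_0}^{\oplus(r-1)}\longrightarrow\bigoplus_{i=1}^r\cC_{L_0\cup L_i}\longrightarrow\cC_\cF\longrightarrow0.
\]
The cobordisms $W_{L_0}$ and $W_{L_0\cup L_i}$ have forms $-I$, so all their degree shifts in (S3) are nonpositive. By \eqref{eq:low}, $H_{k-1}(\cC_{L_0})=0$ for $k>D$. Together with Lemma \ref{lem:degree}, this shows that
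\[
\bigoplus_iH_k(\cC_{L_0\cup L_i})\longrightarrow HF^-_k(Y^+)
\]
is surjective for $k>D$.

Now let $k>\max_id(Y_i,\ft)$. By (S3), the part of the left side over $\ft$ is a finite sum of groups $HF^-_{k'}(Y_i,\ft)$ with $k'\geq k$. These consist of $U$-torsion. Hence so does $HF^-_k(Y^+,\ft)$, and $d(Y^+,\ft)\leq\max_id(Y_i,\ft)$.
\end{proof}

\section{Rational homology 3-spheres with prescribed correction terms and fillings}\label{sec:main}
To deduce Theorem \ref{thm:main}, we need lattices for which $d_\Lambda$ has a high peak at a given pair of conjugate spin$^c$ structures. In lattice arguments we change sign and use positive definite forms.

\begin{lemma}\label{lem:peak}
Let $L$ be a positive definite lattice, $q$ a refinement of its form on $G_L$, and $N>0$. There are a positive definite lattice $L'$, an isometry $G_{L'}\cong G_L$, and $\xi\in\Char(L')$ with $q_\xi=q$, such that $|\eta|^2\geq|\xi|^2+N$ for every $\eta\in\Char(L')$ with $q_\eta\neq q,\bar q$.
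\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\ft\in\Spinc(Y)$. By Lemma \ref{lem:peak}, there is a negative definite lattice $\Lambda$ presenting $Y$ such that
\[
d_\Lambda(\ft')-d_\Lambda(\ft)\leq f(\ft')-f(\ft)\qquad\text{for all }\ft'.
\]
Here both sides vanish if $\ft'=\ft$ or $\bar\ft$. Take $Y_\Lambda$ from Proposition \ref{prop:sharp}. Since $Y_\Lambda\sim Y$, the number $f(\ft)-d(Y_\Lambda,\ft)$ is an even integer. Summing with copies of $\pm\Sigma$ gives $Y_\ft\sim Y$ with $d(Y_\ft,\cdot)\leq f$ and $d(Y_\ft,\ft)=f(\ft)$.

Apply Theorem \ref{thm:max} to all the $Y_\ft$ together with $Y_{\Lambda_1},\dots,Y_{\Lambda_r}$. The resulting manifold $Y'$ has $d(Y',\cdot)=f$. It has the required fillings because $Y_{\Lambda_i}\preceq Y'$.
\end{proof}

Lemma \ref{lem:peak} will follow from a statement about even lattices. For an even lattice $K$, the group $G_K$ carries the quadratic form $|x|^2\in\Q/2\Z$.

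\begin{lemma}\label{lem:long}
Let $K$ be an even positive definite lattice of rank $k\geq3$, and let $R>0$. There is an even positive definite lattice $K'$, with an isomorphic quadratic form on $G_{K'}$, such that $|v|^2\geq R$ for all $v\in K'^*\setminus K'$.
\end{lemma}
\begin{proof}
Let $p\equiv1\pmod{8\det K}$ be a large prime. Identify $K(p)^*$ with $K^*$, with norm $|y|^2/p$. Then $G_{K(p)}$ is the orthogonal sum of a copy of $G_K$ and of $K/pK$ with the form $y\cdot y'/p$. By quadratic reciprocity, $\det K$ is a square modulo $p$. So there are isometries $\phi$ from $K/pK=K^*/pK^*$ to the standard form on $\F_p^k$.

The root lattice $A_{p-1}$ has discriminant group $\Z/p$ with form $-jj'/p$. Vectors in the class $j$, with $|j|<p/2$, have norm at least $|j|(p-|j|)/p\geq|j|/2$. Adjoin the graph of $\phi$ to $K(p)\oplus A_{p-1}^k$. The resulting lattice $K'$ is even since $p$ is odd, and $G_{K'}\cong G_K$. Its dual consists of the pairs $(y,a)\in K^*\oplus(A_{p-1}^*)^k$ with $[a]=\phi(y)$, and such a pair lies in $K'$ if $y\in K$.

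Suppose that $(y,a)\notin K'$ has norm less than $R$. Then $0<|y|^2<Rp$, and $\phi(y)$ is represented by an integer vector $j$ with $\sum|j_i|<2R$. There are $O(p^{k/2})$ such pairs $(y,j)$, and $y\notin pK^*$ when $p$ is large. If $\phi$ is chosen uniformly at random, Witt's theorem shows that $\phi(y)$ is uniformly distributed among the nonzero vectors of a given norm in $\F_p^k$. There are at least $p^{k-1}/2$ of these. So the probability that some $(y,a)$ as above exists is $O(p^{1-k/2})$, which is less than $1$ for large $p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:peak}]
Choose $\xi\in\Char(L)$ with $q_\xi=q$. Add many copies of $\langle1\rangle$ to $L$ and give $\xi$ the coordinate $1$ in each. Then $\xi$ is primitive in $L^*$, $|\xi|^2\geq N$, and $\rk L\geq4$. The lattice $K=L\cap\xi^\perp$ is even. Put $J=L\cap\Q\xi$, so that $L$ is the overlattice of $J\oplus K$ given by a subgroup of $G_J\oplus G_K$.

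Take $K'$ from Lemma \ref{lem:long} with $R=|\xi|^2$, and let $L'$ be the overlattice of $J\oplus K'$ given by the same subgroup. Norms of corresponding classes agree modulo $2$. So $L'$ is integral, $G_{L'}\cong G_L$, and $\xi$ is characteristic for $L'$ with refinement $q$.

Let $\eta=\xi+2(u,v)$, where $(u,v)\in L'^*\subset J^*\oplus K'^*$. If $v\notin K'$, then $|\eta|^2\geq4|\xi|^2$. If $v\in K'$, then $u\in L^*\cap\Q\xi=\Z\xi$, so $\eta=(j\xi,2v)$ with $j$ odd and $q_\eta=q_{j\xi}$. When $q_\eta\neq q,\bar q$ this forces $|j|\geq3$, so $|\eta|^2\geq9|\xi|^2$.
\end{proof}

\section{Rational homology 3-spheres bounding exactly a prescribed set of lattices}\label{sec:exact}
We now prove Theorem \ref{thm:exact}. The 3-manifold comes from Section \ref{sec:max}, and the work is to show that its correction terms allow no other lattice.

Put $L_i=-\Lambda_i$ and $n=\rk L_i$. Lattices in one genus are rationally equivalent by a transformation that is integral and invertible at any prescribed finite set of primes \cite[Chapter 9]{Cas}. So we may regard all the $L_i$ as lattices in $V=L_1\otimes\Q$, in such a way that $L_i$ and $L_1$ have the same completions outside a finite set of primes $S_i$. We may take $S_2,\dots,S_r$ pairwise disjoint and prime to $2\det L_1$. Let $S$ be their union. Choose an integer $Q$, whose set of prime factors is $S$, with $Q\sum_iL_i\subset\bigcap_iL_i$.

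Let $m$ be even and prime to $Q$. Multiply the form on $V$ by $m$, and put
\[
P_i=L_i(m)^*,\qquad P=\sum_iP_i,\qquad G=P\Big/\sum_iL_i(m).
\]
Let $\pi\colon P\to G$ be the projection. At primes in $S$ all the $L_i(m)$ are unimodular, and at the other primes they coincide. Hence $\pi$ identifies each $G_{L_i(m)}$ with $G$, and the quadratic forms of these even lattices on $G$ agree. Also $QP\subset\bigcap P_i$. Nonzero vectors of $\ker\pi$ have length at least a constant times $\sqrt m$.

\subsection{Two lemmas on sublattices of $\Z^N$}
The first lemma is an elementary case of representation with congruence conditions; compare \cite{HKK}.

\begin{lemma}\label{lem:complement}
For infinitely many even $m$ prime to $Q$, there are a positive definite lattice $\Gamma$ and a sign-reversing isometry $G\to G_\Gamma$ such that every gluing $L_i(m)\cup\Gamma$ is isomorphic to $\Z^{n+\rk\Gamma}$.
\end{lemma}
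\begin{proof}
For $p\in S_i$, the two unimodular lattices $(L_1)_p$ and $(L_i)_p$ have orthogonal splittings
\[
(L_1)_p=K_p\oplus\bigoplus_j\langle e_j,f_j\rangle,\qquad(L_i)_p=K_p\oplus\bigoplus_j\langle p^{a_j}e_j,p^{-a_j}f_j\rangle,
\]
where $e_j,f_j$ are hyperbolic pairs and $a_j\geq1$ \cite[\S82]{OM}. Let $U_1=\Z^N$ be the sum of one block $\Z^{p^{a_j}}$ for each pair $(p,j)$ with $p\in S$, and of $n+1$ further coordinates. Let $U_i\subset\Q^N$ be the image of $U_1$ under the reflections in the vectors $(1,\dots,1)$ of the blocks with $p\in S_i$.

Such a reflection changes its block only at $p$, and the quotient of the block by its intersection with its image is cyclic of order $p^{a_j}$. So $(U_1)_p$ and $(U_i)_p$ have splittings as above with the same exponents. Their common summand has rank greater than $n$, and therefore represents $K_p$. We obtain, for each $p\in S$, an isometric embedding $\iota_p\colon(L_1)_p\to(U_1)_p$ whose linear extension carries $(L_l)_p$ into $(U_l)_p$ for all $l$. Moreover $QU_1\subset U_i$, and
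\begin{equation}\label{eq:index}
[U_1:U_1\cap U_i]=[L_1:L_1\cap L_i].
\end{equation}

Fix a basis of $L_1$ with Gram matrix $A$, and choose an integer matrix $\iota_0$ congruent to $\iota_p$ modulo $Q^4$ for every $p\in S$. Then $A-\iota_0^T\iota_0=Q^4R$ with $R$ integral. Call a matrix a \emph{sum of squares} if it equals $H^TH$ for an integer matrix $H$. Symmetric diagonally dominant integer matrices with positive diagonal are sums of squares, and so is a suitable square multiple of any positive definite integer matrix. Hence there is an even $t_0>0$ such that $t_0A-I$ is a sum of squares. For large $h$ and $t=1+ht_0$, we can then write
\[
R+tA-I=\big(R+A+(h-1)I\big)+h(t_0A-I)=H^TH.
\]

Put $m=1+tQ^4$, which is even and prime to $Q$. The map $\iota=(\iota_0,Q^2I,Q^2H)$ embeds $L_1(m)$ isometrically in $\Z^N\oplus\Z^{N'}$. Add $\Z^{N'}$ to every $U_i$. Since $\iota\equiv\iota_p\pmod{Q^2}$ for $p\in S$, we have $\iota(L_i(m))\subset U_i$. This embedding is primitive at $p\notin S$ because of the block $Q^2I$, and it splits at $p\in S$ because $L_i(m)$ is unimodular there.

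Let $\Gamma_i$ be the orthogonal complement of $L_i(m)$ in $U_i$. The $\Gamma_i$ coincide at $p\notin S$. At $p\in S$ we have $(U_i)_p=L_i(m)_p\oplus(\Gamma_i)_p$, so \eqref{eq:index} gives $(\Gamma_i)_p=(\Gamma_1)_p$. Thus $U_i=L_i(m)\cup\Gamma_1$. The gluing maps are determined at the primes outside $S$, so they agree.
\end{proof}

The second lemma extends the averaging arguments of \cite{OwS} and \cite[Section 3]{CP} to sublattices of arbitrary rank and index.

\begin{lemma}\label{lem:average}
A sublattice $L\subset\Z^N$ with no vector of norm $1$ has a characteristic covector with $|\xi|^2\leq\frac45\rk L$.
\end{lemma}
\begin{proof}
Choose $\chi$ uniformly in the compact group $\{\chi\in(\R/\Z)^N\mid\chi\cdot L=0\}$, and represent its coordinates in $[-\frac12,\frac12)$. No basis vector lies in $L$, so each coordinate is a nontrivial character of this group. Hence $\mathbb E\sin^2(\pi\chi_j)=\frac12$, and $\mathbb E\,4\chi_j^2\geq2/\pi^2>\frac15$.

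Given $\chi$, choose the numbers $x_j\in\{2\chi_j-1,2\chi_j+1\}$ independently with mean zero. Their variances are $1-4\chi_j^2$. For $v\in L$ we have $x\cdot v\equiv\sum v_j\equiv v\cdot v\pmod2$. So $\xi=\Pi x$ is characteristic, where $\Pi$ is the orthogonal projection onto $L\otimes\R$. Finally,
\[
\mathbb E|\xi|^2=\sum_j\Pi_{jj}\,\mathbb E(1-4\chi_j^2)\leq\tfrac45\rk L.\qedhere
\]
\end{proof}

\subsection{Excluding other fillings}
\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $m$ be as in Lemma \ref{lem:complement}, and large in terms of $L_1,\dots,L_r\subset V$. For $x\in G$ put
\[
\nu(x)=\min\{|y|^2\mid y\in P_1\cup\dots\cup P_r,\ \pi(y)=x\}.
\]
The characteristic covectors of $L_i(m)$ are the vectors $2y$ with $y\in P_i$. The refinement of $2y$ depends only on $x=\pi(y)$; call the corresponding spin$^c$ structure $\ft_x$. All the $\Lambda_i(m)$ present the boundary of any 2-handlebody with form $\Lambda_1(m)$. By Proposition \ref{prop:sharp} and Theorem \ref{thm:max}, there is $Y$ with $H^2(Y)=G$ such that $[\Lambda_i(m)]\in\inter(Y)$ for all $i$, and
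\[
d(Y,\ft_x)=\max_id_{\Lambda_i(m)}(\ft_x)=\frac n4-\nu(x).
\]

Let $X$ be any negative definite filling of $Y$, and let $L$ be the negative of its form. If $\fs|_Y=\ft_x$ and $\xi\in L^*$ is the image of $c_1(\fs)$, then \eqref{eq:osgeneral} reads
\begin{equation}\label{eq:nu}
4\nu(x)\leq n+|\xi|^2-\rk L.
\end{equation}

\emph{Step 1: the form of $X$ presents $Y$.} Let $G_0\subset G$ be the image of the torsion subgroup of $H^2(X)$. By Theorem \ref{thm:elkies}, we can choose $\fs$ with $|\xi|^2\leq\rk L$. Changing $\fs$ by torsion classes in \eqref{eq:nu} gives $\nu\leq n/4$ on a coset of $G_0$. So every element of $G_0$ has a lift to $P$ of length at most $\sqrt n$. For large $m$, $\ker\pi$ has no nonzero vector of length at most $3\sqrt n$. The lifts then form a finite subgroup of $P$, and so $G_0=0$.

By duality, the image of $H^2(X)\to G$ is the annihilator of $G_0$ under the linking form. It is therefore all of $G$, and restriction identifies $G_L$ with $G$.

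\emph{Step 2: the rank is bounded.} Let $(\xi,\eta)$ be a characteristic vector of $L\cup\Gamma$, with $[\xi]=\ft_x$. Choose $i$ and $y\in P_i$ over $x$ with $|y|^2=\nu(x)$. Then $(2y,\eta)$ is characteristic in the standard lattice $L_i(m)\cup\Gamma$, so
\[
4\nu(x)+|\eta|^2\geq n+\rk\Gamma.
\]
With \eqref{eq:nu} this gives $|\xi|^2+|\eta|^2\geq\rk L+\rk\Gamma$. By Theorem \ref{thm:elkies}, $L\cup\Gamma$ is standard.

Now split off all summands $\langle1\rangle$ from $L$, and call what remains $L$. Inequality \eqref{eq:nu} still holds for all $\xi\in\Char(L)$. Since $\nu\geq0$, Lemma \ref{lem:average} gives $\rk L\leq5n$.

\emph{Step 3: a linear map $L^*\to P$.} Below, $C\geq1$ is a sufficiently large constant depending only on $n$. Since $L$ has minimum at least $1$, the successive minima of $L^*$ are bounded in terms of $n$, by transference. So a Minkowski-reduced basis $(b_j)$ of $L^*$ satisfies
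\[
\sum_j|b_j|\leq C,\qquad\sum_j|a_j||b_j|\leq C\Big|\sum_ja_jb_j\Big|\quad\text{for all }a_j\in\R.
\]
Fix $\xi_0\in\Char(L)$ with $|\xi_0|^2\leq\rk L$, and let $[\xi_0]=\ft_{x_0}$. Applying \eqref{eq:nu} to $\xi_0+2u$, we find for every $u\in L^*$ a vector
\[
y(u)\in P_1\cup\dots\cup P_r\quad\text{with}\quad\pi(y(u))=x_0+[u],\quad|y(u)|\leq|u|+C.
\]

Put $R=100CQ$. If $|u|,|u'|\leq CR$, then $y(u+u')-y(u)-y(u')+y(0)$ is a vector of $\ker\pi$ whose length is bounded independently of $m$. For large $m$ it is zero. Define a homomorphism $\psi\colon L^*\to P$ by $\psi(b_j)=y(b_j)-y(0)$. Then $\pi\psi(u)=[u]$ for all $u$, and adding one basis vector at a time shows that
\[
y(u)=y(0)+\psi(u)\qquad\text{for }|u|\leq R.
\]

Extend $\psi$ linearly over $\R$, and let $v$ be a unit vector at which its operator norm is attained. There is $u\in L^*$ within distance $C$ of $Rv/2$, and $|\psi(u)|\leq|u|+2C$. Hence
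\begin{equation}\label{eq:norm}
\|\psi\|\leq\frac{R/2+3C}{R/2-C}<\sqrt2.
\end{equation}

\emph{Step 4: the image lies in one $P_i$.} Every class in $L^*/QL^*$ has a representative of length at most $R$, and $QP\subset\bigcap P_i$. So the whole coset $y(0)+\psi(L^*)$ lies in $\bigcup P_i$.

The group $P/\bigcap P_i$ is the product of its $S_j$-primary parts $E_j$, for $j\geq2$. The image of our coset is accordingly a product of cosets $T_j\subset E_j$. All the $P_i$ with $i\neq j$ have the same image $E_j'$ in $E_j$; let $E_j''$ be the image of $P_j$. Then $T_j\subset E_j'\cup E_j''$. A coset of odd order is not a union of two proper subcosets, so $T_j$ lies in $E_j'$ or in $E_j''$. If $T_j\not\subset E_j'$ for two values of $j$, some element of the product would lie in none of the $P_i$. So this happens for at most one $j$. It follows that the coset, and hence $\psi(L^*)$, lies in a single $P_i$.

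\emph{Step 5: conclusion.} The map $\psi\colon L^*\to L_i(m)^*$ induces the identity of $G$, so $u\cdot u'\equiv\psi(u)\cdot\psi(u')\pmod\Z$. Thus the self-adjoint operator $T=1-\psi^*\psi$ maps $L^*$ into $L\subset L^*$, and its characteristic polynomial is integral. By \eqref{eq:norm}, its eigenvalues lie in $(-1,1]$. The product of the nonzero eigenvalues is a nonzero integer, so they all equal $1$.

Hence $T$ is an orthogonal projection with $TL^*\subset L$. It splits $L$ as $U\oplus L'$, where $U=TL$ is unimodular and $\psi$ is an isometric embedding on $L'^*$. The group $G_{L'}\cong G$ surjects onto $(\Z/m)^n$, so $\rk L'=n$. Also $\det L'=|G|=\det L_i(m)$. Therefore $\psi(L'^*)=L_i(m)^*$ and $L'\cong L_i(m)$.

Finally, apply \eqref{eq:nu} to $(\xi,0)$ with $\xi\in\Char(U)$. This gives $|\xi|^2\geq\rk U$, so $U$ is standard by Theorem \ref{thm:elkies}. Since $L$ has no vector of norm $1$, we get $U=0$. The form of $X$ is thus stably equivalent to $\Lambda_i(m)$.
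\end{proof}

\section{Definite lattices bounded by Brieskorn spheres}\label{sec:brieskorn}
Theorem \ref{thm:brieskorn} is independent of the preceding sections. It comes from reading Newman's tridiagonal normal form \cite{New} as a configuration of curves. We include a proof of the normal form.

\begin{lemma}\label{lem:newman}
A definite unimodular lattice $\Lambda$ of rank $n\geq2$ has a basis $v_1,\dots,v_n$ with $v_i\cdot v_j=0$ for $|i-j|\geq2$ and $v_i\cdot v_{i+1}=1$ for $i\leq n-2$.
\end{lemma}
\begin{proof}
Suppose that $K$ is a definite lattice of rank at least $2$, and that $\phi\in K^*$ is primitive and generates $K^*/K$. Put $K'=\ker\phi$ and choose $v\in K$ with $\phi(v)=1$. Restriction $K^*\to K'^*$ is onto and kills $\phi$. So the image $\phi'$ of $v$ generates $K'^*/K'$. If $\rk K'\geq2$, the Smith normal form shows that every class in this cyclic group contains a primitive vector of $K'^*$. We can then make $\phi'$ primitive by adding an element of $K'$ to $v$.

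Start with $K=\Lambda$ and any primitive $\phi$, and repeat this step with $(K',\phi')$ until the rank is $1$. The successive vectors $v$, followed by a generator of the last lattice, form the required basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brieskorn}]
Take the basis of Lemma \ref{lem:newman}. Put $a_i=-v_i\cdot v_i\geq2$ and $b=v_{n-1}\cdot v_n$, choosing the sign of $v_n$ so that $b\geq0$. A linear chain with weights at most $-2$ is never unimodular, so $b\geq2$. Consider the star-shaped plumbing with central weight $-1$ and the following three legs, read outwards:
\[
(\underbrace{-2,\dots,-2}_{b-1}),\qquad(-a_n-b),\qquad(-a_{n-1}-b,\,-a_{n-2},\dots,-a_1).
\]
Blow down the central sphere and then, one by one, the spheres of the first leg. Each of these $b$ blow-downs raises by $1$ the self-intersections of the innermost spheres of the other two legs, and also their intersection number. The remaining spheres have the Gram matrix of $v_1,\dots,v_n$.

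The plumbing lattice is therefore $\Lambda\oplus\langle-1\rangle^b$, which is negative definite and unimodular. So the determinants $p,q,r$ of the legs, taken positive, are pairwise coprime, and the graph is the minimal good resolution graph of $x^p+y^q+z^r=0$. The blown-down resolution has form $\Lambda$, and it is minimal because $\Lambda$ has no vector of square $-1$. Only the central vertex has valency greater than the absolute value of its weight. For such graphs, Ozsv\'ath and Szab\'o \cite{OSplumb} proved that the correction term equals $\delta$ of the plumbing lattice. Hence $d(\Sigma(p,q,r))=\delta(\Lambda)$.
\end{proof}

\begin{example}
For $a_1=\dots=a_7=2$, $a_8=8$ and $b=3$, the lattice is even and has determinant $8\cdot8-9\cdot7=1$. So the minimal resolution of $x^3+y^{11}+z^{29}=0$ has form $-E_8$.
\end{example}

\end{document}
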